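\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\hL}{{\widehat L}}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
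\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title{L\'evy flights in smooth periodic potentials and the classification of their decorated limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a classical particle in a smooth periodic potential in the plane can perform L\'evy flights, and we determine which ones.
For $\alpha\in(1,2)$, an $\alpha$-stable L\'evy process decorated with continuous excursions is the scaling limit of the position of such a particle if and only if its law is invariant under time reversal.
The potentials that we construct have ergodic flow on the whole energy surface, the energy being the maximum of the potential.
In particular, every symmetric $\alpha$-stable process arises, including the one generated by the fractional Laplacian. So do limits that cannot be reached in any Skorohod topology.
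\end{abstract}

\section{Introduction}
\label{sec:intro}

Consider a particle moving in the plane according to Newton's equation
\begin{equation} \label{eq:newton}
\ddot q=-\nabla V(q),
\end{equation}
where the potential $V$ is periodic. When the motion is chaotic, the position should resemble a stochastic process on large scales.
For hard scatterers with finite horizon, the limit is Brownian motion~\cite{BS}. Diffusion is also known for Coulombic potentials~\cite{Kn} and for certain soft billiards~\cite{BT}.
With infinite horizon the normalisation becomes $(n\log n)^{1/2}$, but the limit remains Gaussian~\cite{SV,CD}.
Smooth potentials with an ergodic energy surface were found in~\cite{DL}.

Since the 1980s, numerical experiments have suggested that smooth potentials can behave quite differently. The particle makes long flights, spreads at rate $n^{1/\alpha}$ with $\alpha\in(1,2)$, and is modelled by an $\alpha$-stable L\'evy process~\cite{GZR,KZ,ZDK}; see also~\cite{KGS} for anomalous diffusion in soft Lorentz gases.
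To our knowledge, such a limit law has not been proved for any smooth potential.

The rigorous theory of stable limits in dynamics has developed around other examples, notably intermittent maps~\cite{Go,MZ} and billiards with flat cusps~\cite{JZ,MV}. (In the latter, an observable is summed over collisions, and the particle itself hardly moves during a long excursion. For infinite cusps, where a stable process appears as a random clock, see~\cite{LPZ}.)
These examples showed that the limiting L\'evy process does not tell the whole story, since each jump is traced out along some curve.
Building on~\cite{Whitt,FFT}, Freitas, Freitas, Melbourne \& Todd~\cite{FFMT} proved convergence to \emph{decorated} L\'evy processes, in which every jump carries one of finitely many profiles.
Chevyrev, Korepanov \& Melbourne~\cite{CKM} relaxed their hypotheses, refined the topology, and showed that the decorations determine the limiting equation for fast-slow systems.

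Two questions remain. Do stable limits, decorated or not, occur for the position of a particle obeying~\eqref{eq:newton}? If so, which ones?
Our main result, Theorem~\ref{thm:main}, answers both: \emph{a decorated $\alpha$-stable L\'evy process, $\alpha\in(1,2)$, occurs for some $C^\infty$ periodic potential if and only if it is invariant under time reversal.}
The result has the following features.
\begin{itemize}
\item[(i)] It concerns the actual position, in physical time, for a fixed potential. The flow is ergodic on the whole energy surface, and any absolutely continuous initial distribution is allowed.
\item[(ii)] Every symmetric spectral measure occurs. In particular, the isotropic fractional heat equation is obtained from Newton's equation, although the potential has only a discrete symmetry group.
\item[(iii)] Apart from reversibility, the law of the profiles is arbitrary. It need not be finitely supported, and profiles may be closed or nonrectifiable. Thus decorated path spaces are needed already for smooth mechanical systems with two degrees of freedom.
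\end{itemize}

\begin{rmk}
Our potentials are constructed for the purpose, and the energy is the critical value $\max V$, so the energy surface contains finitely many equilibria per cell. We claim nothing about neighbouring energies, or about specific potentials such as those studied numerically.
\end{rmk}

The proof starts from a Nash--Moser argument on the round sphere. The method goes back to Guillemin~\cite{Gu}. It was recently used by Liu, Liu, Ures \& Zhang~\cite{LLUZ} and by Clarke~\cite{Cl} to prescribe the return map of a geodesic flow on a disc, and by Chen \& Yang~\cite{CY} to prescribe it on a whole Birkhoff annulus. Proposition~\ref{prop:NM} is a version of these results, closest to~\cite[Section~3]{CY}. We include a proof since our geometry and support condition are different.
The main new step is a grafting construction that inserts \emph{discontinuous} area-preserving maps into the flow of a smooth potential, exactly and without creating any unwanted orbits.
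We also borrow a commutator trick from the theory of topological full groups~\cite{Ma}, the idea of using a mechanical system as a computer~\cite{Mo,MR}, and Bennett's device of undoing a computation~\cite{Be}.

The paper is arranged as follows.
Section~\ref{sec:informal} gives examples and an outline of the construction.
Decorated L\'evy processes are defined in Section~\ref{sec:dec}, and the main theorem is stated in Section~\ref{sec:main}.
Sections~\ref{sec:NM} and~\ref{sec:graft} develop the geometric tools.
The potential is built in Section~\ref{sec:pot} and the limit law is proved in Section~\ref{sec:limit}.
Section~\ref{sec:ex} returns to the examples.

\paragraph{Notation}
We write $a\ll b$ or $a=O(b)$ if $a\le Cb$ for a constant $C$, and $\to_\mu$ for weak convergence with respect to $\mu$. Smooth means $C^\infty$, and a map of surfaces is symplectic if it preserves area and orientation. The group of compactly supported Hamiltonian diffeomorphisms of $U$ is $\Ham(U)$. From Section~\ref{sec:graft} onwards, statements about piecewise defined maps and their orbits are understood modulo null sets.

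\section{Examples and informal description}
\label{sec:informal}

Let $V\in C^\infty(\R^2)$ be periodic with respect to a lattice $\Lambda$, and fix an energy $E>\min V$. The energy surface
\[
M=\{(q,\dot q)\in(\R^2/\Lambda)\times\R^2:\tfrac12|\dot q|^2+V(q)=E\}
\]
carries the invariant Liouville probability measure $\mu$. Under $\mu$, the position is uniform on $\{V<E\}$ and the direction of motion is uniform and independent of the position. Lifting trajectories to $\R^2$, define
\[
W_n(t)=n^{-1/\alpha}\big(q(nt)-q(0)\big),\qquad t\in[0,1].
\]

\subsection{Three limit laws}

Let $\alpha\in(1,2)$. Each of the following occurs for some smooth $V$ with ergodic flow on $M$.

\begin{example} \label{ex:1}
$W_n$ converges in the Skorohod $\cM_1$ topology to any prescribed symmetric $\alpha$-stable L\'evy process. In the isotropic case, the law of $W_n(t)$ converges to the fundamental solution of
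$\partial_tu=-(-\Delta)^{\alpha/2}u$.
\end{example}

\begin{example} \label{ex:2}
The finite-dimensional distributions of $W_n$ converge to those of the isotropic process, but long flights follow semicircles. Convergence then fails in all four Skorohod topologies.
\end{example}

\begin{example} \label{ex:3}
Long flights follow closed loops. Then $W_n(t)\to0$ in probability for each~$t$, whereas $\max_t|W_n(t)|$ converges to a Fr\'echet law of index $\alpha$.
\end{example}

\subsection{Outline of the construction}

By the Maupertuis principle, trajectories of energy $0$ in a potential $V\le0$ are reparametrised geodesics of the metric $-2V|dq|^2$.
If $\Pi:\C/\Lambda\to S^2$ is an elliptic function, then the pullback of the round metric has this form with $V$ smooth. Almost all of its geodesics are closed. The zeros of $V$ are cone points, and a beam of geodesics meeting a cone point is cut cleanly in two.

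We slit such a torus along a few arcs and graft in chains of nearly round spheres. The result is again a torus covering the sphere, so it again defines a smooth potential. A geodesic that crosses a slit passes through the chain and comes out at another point of the slit. We show that a chain can be designed to exchange two prescribed beams and to fix everything else.

Using finitely many such exchanges, we join all the closed geodesics into one ergodic system, a suspension over a Bernoulli map. At each return, the particle may read a lattice path from an infinite list and follow it. The list is stored in the graphs of finitely many functions. These functions are smooth because $\alpha>1$ makes the total flux needed for the $l$'th path decay faster than any power of $l$.

\section{Decorated stable L\'evy processes}
\label{sec:dec}

Let $\cC$ be the set of continuous curves $\gamma=(\gamma_0,\gamma_1):[0,1]\to[0,1]\times\R^2$ whose time component $\gamma_0$ is nondecreasing and onto. Define the Fr\'echet distance
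\[
d(\gamma,\gamma')=\inf_\lambda\max\big\{|\gamma_0\circ\lambda-\gamma_0'|_\infty,\,|\gamma_1\circ\lambda-\gamma_1'|_\infty\big\},
\]
where $\lambda$ runs over increasing homeomorphisms of $[0,1]$. After identifying curves at distance zero, $\cC$ is a separable metric space. A continuous function such as $W_n$ is identified with its graph. A maximal subarc on which time is constant is an \emph{excursion}.

This is the metric of~\cite{CKM} restricted to paths with continuous excursions; see also~\cite[Section~15.7]{Whitt}. It records jointly the two kinds of information kept by the space $F'$ of~\cite{FFT,FFMT}, namely the times of excursions and the order in which points are visited.

A \emph{profile} is a continuous function $P:[0,1]\to\R^2$ with $P(0)=0$ whose range has diameter~$1$. Let $\cP$ be the set of profiles with the uniform metric.
Fix $\alpha\in(1,2)$ and a finite nonzero Borel measure $\nu$ on $\cP$. Let $\{(t_i,r_i,P_i)\}$ be a Poisson process on $[0,1]\times(0,\infty)\times\cP$ with intensity $dt\times\alpha r^{-\alpha-1}dr\times\nu$. For $\eps>0$, set
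\begin{equation} \label{eq:Leps}
L^\eps(t)=\sum_{t_i\le t,\ r_i>\eps}r_iP_i(1)-tc_\eps,
\qquad c_\eps=\frac{\alpha\eps^{1-\alpha}}{\alpha-1}\int_\cP P(1)\,d\nu(P).
\end{equation}
By the L\'evy--It\^o construction, $L^\eps$ converges uniformly almost surely as $\eps\to0$ to a mean zero $\alpha$-stable L\'evy process $L$ (possibly degenerate).

\begin{defn}
The \emph{decorated L\'evy process} $\hL_\nu\in\cC$ is obtained from the graph of $L$ by inserting the excursion $L(t_i^-)+r_iP_i$ at each time $t_i$.
\end{defn}

Define $\hL^\eps_\nu$ in the same way from $L^\eps$ and the points with $r_i>\eps$. Then $d(\hL^\eps_\nu,\hL_\nu)\le\eps+|L^\eps-L|_\infty\to0$. Multiplying the space component of $\hL_\nu$ by $a>0$ gives a process distributed as $\hL_{a^\alpha\nu}$.

The \emph{reversal} of a path $P$ is $\check P(s)=P(1-s)-P(1)$. The reversal of $\gamma\in\cC$ has time component $1-\gamma_0(1-s)$ and space component $\check\gamma_1$. We call $\hL_\nu$ \emph{reversible} if it has the same law as its reversal.

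The reversal of $\hL_\nu$ is distributed as $\hL_{\check\nu}$, where $\check\nu$ is the image of $\nu$ under $P\mapsto\check P$. Since the excursions can be read off from the curve, the law of $\hL_\nu$ determines, and is determined by, the image of $\nu$ in the space of profiles modulo reparametrisation. Hence $\hL_\nu$ is reversible if and only if $\nu$ and $\check\nu$ have the same image there. In that case,
\begin{equation} \label{eq:sym}
\hL_\nu=_d\hL_{\bar\nu},\qquad \bar\nu=\tfrac12(\nu+\check\nu).
\end{equation}

\section{Main theorem}
\label{sec:main}

\begin{thm} \label{thm:main}
Let $\alpha\in(1,2)$ and let $\nu$ be a finite nonzero Borel measure on $\cP$. The following are equivalent.
\begin{itemize}
\item[(a)] $\hL_\nu$ is reversible.
\item[(b)] There are a smooth periodic potential and an energy for which $W_n\to_\mu\hL_\nu$ in $\cC$.
\item[(c)] There is a smooth potential $V$, periodic with respect to a triangular lattice and attaining its maximum at finitely many points per cell, with the following properties. The flow on the energy surface $E=\max V$ is ergodic, and $W_n\to_{\mu'}\hL_\nu$ in $\cC$ for every probability measure $\mu'$ that is absolutely continuous with respect to $\mu$.
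\end{itemize}
\end{thm}

\begin{rmk}
The range of $\alpha$ cannot be extended to $(0,1]$. The speed is bounded, so $W_n$ is then uniformly bounded and has no nonzero stable limit.
\end{rmk}

Clearly (c) implies (b). Flowing for time $n$ and then reversing the velocity preserves $\mu$, and replaces $W_n$ by its reversal. Reversal is continuous on $\cC$, so (b) implies (a). Sections~\ref{sec:NM} to~\ref{sec:limit} prove that (a) implies (c).

\section{Nearly round spheres}
\label{sec:NM}

Let $N$ be the unit tangent bundle of the round sphere $(S^2,g_0)$, with Liouville form $\lambda$ and velocity reversal $R:N\to N$. Functions on $S^2$ are regarded as functions on $N$.
For $f\in C^\infty(S^2)$, let $G_f$ be the Reeb field of $\lambda_f=e^f\lambda$. Its flow $\phi_f^t$ is the geodesic flow of $e^{2f}g_0$, with velocities rescaled to lie in $N$.
Fix concentric closed discs $B\subset\Int B'$ in $S^2$ with radii less than $\frac\pi2$. Let $N_B$ be the part of $N$ lying over $B$.

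\begin{prop} \label{prop:NM}
Let $\lambda'$ be a $1$-form on $N$ with $R^*\lambda'=-\lambda'$ and $\lambda'=\lambda$ on $N_B$. If $\lambda'$ is sufficiently $C^\infty$-close to $\lambda$, then $\lambda'=\Psi^*\lambda_f$, where $f=0$ on $B'$ and $\Psi$ is a diffeomorphism of $N$ equal to the identity on $N_B$.
\end{prop}

We use the language of Hamilton~\cite{Ha} and two of his results.
First, a smooth tame map between tame spaces is locally surjective if its derivative has a smooth tame family of right inverses~\cite[Theorem~III.1.1.3]{Ha}.
Second, if a smooth tame family of linear maps has a continuous tame family of inverses, then the inverses form a smooth tame family~\cite[Theorem~II.3.1.1]{Ha}.
Recall that products, compositions, inverses of diffeomorphisms and finite time flows are smooth tame operations.

Define
\[
\cA=\{f\in C^\infty(S^2):f|_{B'}=0\},\qquad
\cE_\pm=\{F\in C^\infty(N):F\circ R=\pm F,\ F|_{N_B}=0\}.
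\]
By symmetrisation and Seeley extension, these are tame direct summands of the ambient spaces, so they are tame. The same holds for the analogous spaces of vector fields and forms. The linear operator to be inverted is
\[
\cD_f:\cA\times\cE_-\to\cE_+,\qquad \cD_f(\varphi,u)=\varphi+G_fu.
\]

Let $\|\cdot\|_s$ be the $H^s$ norm, where $s\ge1$ is an integer. Throughout this section, $f$ lies in a small neighbourhood of $0$ in $\cA$. Implied constants may depend on $s$, but this neighbourhood and the integer $r_0$ do not.
Suppose that a compactly supported function $c_f$, and a map $z_f$ that is a submersion near $\supp c_f$, depend smoothly and tamely on $f$. The chain rule and interpolation give
\begin{equation} \label{eq:comp}
\|c_f\cdot h\circ z_f\|_s\ll\|h\|_s+\|f\|_{s+r_0}\|h\|_1.
\end{equation}

For a vector $m$ whose great circle meets $B'$, let $m_*$ be the vector on its round orbit that is closest to the centre of $B$. It depends smoothly on $m$. If the orbit meets $N_B$, then it does so in a single arc containing $m_*$.

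\begin{lemma} \label{lem:round}
$\cD_0$ is onto.
\end{lemma}

\begin{proof}
Let $F\in\cE_+$. The Funk transform is a bijection on smooth even functions on $S^2$ (see for example~\cite{Gu}). Hence there is an even function $\varphi_0$ with the same integral as $F$ over every great circle.
Since $B'\cap(-B')=\emptyset$, there exists $\chi\in\cA$ with $\chi(x)+\chi(-x)=2$. Then $\varphi=\chi\varphi_0\in\cA$ has the same integrals.
So $F-\varphi=G_0u$, where $u=\frac1{2\pi}\int_0^{2\pi}t\,(F-\varphi)\circ\phi_0^t\,dt$.

On $N_B$ we have $G_0u=0$, and hence $u(m)=u(m_*)$. Let $\zeta$ be a flow-invariant cutoff, equal to $1$ on orbits meeting $N_B$ and supported where $m_*$ is defined. Subtract $\zeta(m)u(m_*)$ from $u$, and take the odd part under $R$.
\end{proof}

\begin{lemma} \label{lem:param}
There is a smooth tame family of linear maps $Q_f:\cE_+\to\cA\times\cE_-$ such that $E_f=1-\cD_fQ_f$ satisfies
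\begin{equation} \label{eq:gain}
\|E_fF\|_{s+1}\ll\|F\|_s+\|f\|_{s+r_0}\|F\|_1\quad\text{for all $s\ge1$.}
\end{equation}
\end{lemma}

\begin{proof}
Write $F\equiv F'$ if $F-F'=G_fu$ with $u|_{N_B}=0$. Given $F\in\cE_+$, we construct $\varphi\in\cA$ such that $F-\varphi$ is equivalent to an error satisfying~\eqref{eq:gain}. Taking the odd part of $u$ and the even part of the error then gives $Q_f$. Every step below is linear in $F$ and is built from the smooth tame operations listed above, integration, and fixed Fourier multipliers.

\vspace{1ex}\noindent\emph{Step 1: localisation.}
Over $B'$ the flow is round. Integrating $F$ from $m_*$ to $m$ solves $G_fu=F$ there, with $u|_{N_B}=0$. Multiply $u$ by a cutoff on $S^2$ that equals $1$ near $B$. This replaces $F$, boundedly in each $H^s$, by an equivalent even function vanishing on a fixed neighbourhood of $N_B$.
By a partition of unity, we may therefore suppose that $F=F_1+F_1\circ R$, where $F_1$ is supported in a small neighbourhood of a point $m_0\notin N_B$.

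Take the great circle through $m_0$ as equator, with longitude $x$. It meets $B'$ in an arc of length less than $\pi$. So we can choose compact intervals $J'\subset\Int J$ of longitudes, with $\pi<|J'|<|J|<2\pi$ and $0\in J$, such that $J'$ avoids $B'$, $J$ avoids $B$, and $m_0$ lies over $\Int J$.

Label nearby orbits of $\phi_f^t$ by the pair $z\in\R^2$ consisting of their latitude and direction at $x=0$. We obtain a flow box $(x,z)\in J\times\Delta$, where $\Delta$ is a small disc. It is disjoint from $N_B$ and from its image under $R$. In this box, $G_f=a^{-1}\partial_x$ with $a>0$. Fix $b\in C_c^\infty(\Int J)$ with integral $1$. Any $H$ supported inside the box satisfies
\begin{equation} \label{eq:box}
H\equiv a^{-1}b(x)\,IH(z),\qquad IH(z)=\int_JaH\,dx.
\end{equation}
Choose $\rho_1,\rho\in C_c^\infty(\Delta)$ with $\rho_1=1$ near $0$ and $\rho=1$ near $\supp\rho_1$. We may suppose that $\rho_1=1$ on $\supp F_1$. Set
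\[
h=IF_1,\qquad h_1=(2\pi)^{-1}(1-\nabla^2)^{1/2}h.
\]

\noindent\emph{Step 2: definition of $\varphi$.}
Let $\rot_\theta:N\to N$ rotate tangent vectors through the angle $\theta$. For small $\theta$ we have $\rot_\theta(x,z)=(x,z+\theta e)$, where $e=e(x,z,\theta)$ is smooth. By the Jacobi equation on the round sphere, $e=\omega(x):=(-\sin x,\cos x)$ when $f$, $z$ and $\theta$ vanish.
Write $e=|e|\omega(\vartheta)$ with $\vartheta$ close to $x$, and let $r=\theta|e|$.
If $\theta_0$, $\Delta$ and $f$ are small, then for each $z\in\Delta$ the map $(x,\theta)\mapsto(\vartheta,r)$ embeds $J\times[-\theta_0,\theta_0]$, with Jacobian $j$ close to $1$. Shrinking $\Delta$, we ensure that $\rot_\theta$ moves the box off itself for $\theta_0\le|\theta|\le\pi$.

Since $|J'|>\pi$, there exists $\chi_0\in C_c^\infty(\Int J')$ with $\sum_{k\in\Z}\chi_0(\vartheta+k\pi)=1$. Define
\[
\chi(x,z)=\rho_1(z)\,a^{-1}j\,\chi_0(\vartheta)\big|_{\theta=0},
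\qquad
\varphi=\int_{-\pi}^{\pi}(\chi h_1)\circ\rot_\theta\,d\theta.
\]
Then $\varphi$ is a function on $S^2$ supported near the arc $J'$, so $\varphi\in\cA$. Write
\[
\varphi=\rho\varphi+(\rho\varphi)\circ R+\varphi^\perp,\qquad\varphi^\perp=(1-\rho-\rho\circ R)\varphi.
\]

\noindent\emph{Step 3: the main term.}
Changing variables,
\[
I(\rho\varphi)(z)=\iint k(z,r,\vartheta)\,h_1(z+r\omega(\vartheta))\,dr\,d\vartheta,
\]
where $k$ is compactly supported, depends smoothly and tamely on $f$, and satisfies $k(z,0,\vartheta)=\rho_1(z)\chi_0(\vartheta)$.
The phase $r\omega(\vartheta)\cdot\zeta/|\zeta|$ is stationary exactly where $r=0$ and $\omega(\vartheta)\perp\zeta$. Its Hessian there has determinant $-1$ and signature $0$. By stationary phase~\cite[Theorem~7.7.5]{Ho}, with $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$,
\[
\frac{\langle\zeta\rangle}{2\pi}\iint k\,e^{ir\omega(\vartheta)\cdot\zeta}\,dr\,d\vartheta=\rho_1(z)+\sigma(z,\zeta),
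\qquad
|\partial_z^\beta\sigma|\ll(1+\|f\|_{|\beta|+r_0})\langle\zeta\rangle^{-1}.
\]
Thus $I(\rho\varphi)=h+\Op(\sigma)h$, where $\Op(\sigma)$ is the operator with symbol $\sigma$.
Now $\sigma$ is compactly supported in $z$. Take its Fourier transform in $z$, and apply Young's inequality together with $\langle\zeta+\zeta'\rangle^{s+1}\ll\langle\zeta\rangle^{s+1}+\langle\zeta'\rangle^{s+1}$. After increasing $r_0$, this gives
\[
\|\Op(\sigma)h\|_{s+1}\ll\|h\|_s+\|f\|_{s+r_0}\|h\|_1.
\]
By~\eqref{eq:box}, $F_1-\rho\varphi\equiv-a^{-1}b\Op(\sigma)h$. By~\eqref{eq:comp}, this error and its composition with $R$ satisfy~\eqref{eq:gain}.

\vspace{1ex}\noindent\emph{Step 4: the remaining directions.}
Let $b_0$ be a bump function of integral $1$ supported close to $t=0$. Since $\varphi^\perp$ is supported away from $N_B$,
\[
\varphi^\perp(m)\equiv\int b_0(t)\,\varphi^\perp(\phi_f^tm)\,dt=\iint c_f(m,t,\theta)\,h_1(z_f(m,t,\theta))\,dt\,d\theta.
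\]
Here $z_f$ is the $z$-coordinate of $\rot_\theta\phi_f^tm$, and $c_f$ is smooth tame in $f$.
Because $\rho=1$ near $\supp\chi$, the amplitude $c_f$ vanishes for $\theta$ near $0$ and $\pm\pi$.

For fixed $m$, the map $(t,\theta)\mapsto\rot_\theta\phi_f^tm$ parametrises the vectors based on a geodesic arc. This surface is transverse to the flow except at vectors tangent to the arc. Hence $\partial z_f/\partial(t,\theta)$ is invertible on $\supp c_f$, and derivatives in $z$ can be expressed as derivatives in $(t,\theta)$.
Write $h_1=(1-\nabla^2)h_2$, so that $\|h_2\|_{s+1}\ll\|h\|_s$. Two integrations by parts give an integral of the same form with $h_2$ in place of $h_1$. For each $(t,\theta)$, the map $m\mapsto z_f$ is a submersion. By~\eqref{eq:comp}, this error also satisfies~\eqref{eq:gain}.
\end{proof}

\begin{lemma} \label{lem:inverse}
$\cD_f$ has a smooth tame family of right inverses for $f$ near $0$.
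\end{lemma}

\begin{proof}
By~\eqref{eq:gain}, $E_f:H^1\to H^2$ is bounded uniformly in $f$. Since $H^2$ embeds compactly in $H^1$, there is an $H^1$-orthogonal projection $S$ onto a finite-dimensional subspace of $\cE_+$ such that $\|(1-S)E_fF\|_1\le\frac14\|F\|_1$.
By Lemma~\ref{lem:round}, $\cD_0$ has a linear right inverse $Q^0$ on this subspace. Then
\[
\cD_f(Q_f+Q^0SE_f)=1-E_f',\qquad E_f'=(1-S)E_f+(\cD_0-\cD_f)Q^0SE_f.
\]
The operator $E_f'$ satisfies~\eqref{eq:gain}, and it has norm at most $\frac12$ on $H^1$ for $f$ small. By induction on $s$,
\[
\|(E_f')^kF\|_s\ll2^{-k}\big(\|F\|_s+\|f\|_{s+r_0}\|F\|_1\big)\quad\text{uniformly in $k\ge0$.}
\]
So the Neumann series defines a continuous tame inverse of $1-E_f'$, which is therefore smooth tame. The required right inverse is $(Q_f+Q^0SE_f)(1-E_f')^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:NM}]
Fix an $R$-invariant metric on $N$. For a small $R$-invariant vector field $Y$ vanishing on $N_B$, let $\Psi(m)=\exp_mY(m)$. The map $(f,Y)\mapsto\Psi^*\lambda_f-\lambda$ is smooth tame, with values in the space of $R$-odd forms vanishing on $N_B$.
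Its derivative in the direction $(\varphi,\dot Y)$ is $\Psi^*(\varphi\lambda_f+{\mathcal L}_Z\lambda_f)$, where $\dot Y\mapsto Z=(D\exp_Y\dot Y)\circ\Psi^{-1}$ is a smooth tame isomorphism with smooth tame inverse.

It remains to solve $\varphi\lambda_f+{\mathcal L}_Z\lambda_f=\beta$ for a given $R$-odd form $\beta$ vanishing on $N_B$.
We have $\beta(G_f)\in\cE_+$, so Lemma~\ref{lem:inverse} gives $(\varphi,u)$ with $\varphi+G_fu=\beta(G_f)$.
The form $\beta-\varphi\lambda_f-du$ annihilates $G_f$. Hence it equals $i_{Z'}d\lambda_f$ for a unique $Z'\in\ker\lambda_f$.
Then $Z=uG_f+Z'$ is $R$-invariant, vanishes on $N_B$, and solves the equation. This right inverse is smooth tame, and Hamilton's theorem applies.
\end{proof}

\section{Grafting}
\label{sec:graft}

Let $\sigma\subset S^2$ be a geodesic arc of length less than $\pi$. In suitable longitude and latitude coordinates, $\sigma=\{x=0,\ |y|\le y_0\}$. Take the disc $B$ to be centred at the midpoint of $\sigma$, with $\sigma\subset\Int B$.

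Let $D$ be the set of eastward unit vectors based on the open meridian $x=0$. It has Darboux coordinates $(p,y)$, where $p$ is the northward component. The vectors that cross $\sigma$ form the rectangle $U=\{|y|<y_0\}\subset D$.

\subsection{Leaf maps}

\begin{defn}
A measure-preserving bijection $g$ of $U$ is a \emph{leaf map} if there is a smooth $f$, vanishing on $B$, with the following properties. Almost every geodesic of $e^{2f}g_0$ crosses $\sigma$, it does so always in the same direction, and the first return map to $U$ is $g$.

Let $\Gamma$ be the group of maps $g$ such that both $g$ and $g^{-1}$ are compositions of an even number of leaf maps.
\end{defn}

The Clairaut integral $c=\cos y\,\sqrt{1-p^2}$ generates a circle action on $D$, induced by rotation about the poles. Every orbit of this action meets $\{y=0\}\subset U$.
Let $\tau$ be the time one map of the Hamiltonian $\eps e^{-1/c}$. It rotates all but countably many of these circles irrationally. So almost every $\tau$-orbit visits $U$.

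Choose two points $z_1,z_2$ on the side $y=y_0$ at which the flow of $e^{-1/c}$ leaves $U$ transversally. For small $\eps>0$ we have $\tau^{-1}z_i\in U$. Then choose small open discs $W_i\subset D$ centred at $z_i$, with disjoint closures, such that
\[
\tau^{-1}\overline W_i\subset U':=U\setminus(\overline W_1\cup\overline W_2).
\]
Define $\jmath:W_i\to U$ to be the identity on $W_i\cap U$ and $\tau^{-1}$ on $W_i\setminus U$. Thus $\jmath$ cuts $W_i$ along a diameter and separates the halves.

\begin{lemma} \label{lem:leaf}
For small $\eps$, the group $\Gamma$ contains $\Ham(U)$. It also contains $\jmath h\jmath^{-1}$, extended by the identity, for every $h\in\Ham(W_i)$, $i=1,2$.
\end{lemma}

\begin{proof}
The round flow identifies the set $N_+$ of all eastward vectors with $(\R/2\pi\Z)\times D$, where the first coordinate is longitude. Let $H(x,z)$ be supported in $\frac\pi2<x<\frac{3\pi}2$, and equal to $b(x)e^{-1/c}$ for $z$ outside a compact set, with $b$ smooth.
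Then $H\,dx$ extends smoothly by zero to $N$, because the derivatives of $x$ are bounded by powers of $1/\cos y\le1/c$.

Consider $\lambda'=\lambda-H\,dx+R^*(H\,dx)$ with $H$ small. Its Reeb flow preserves $N_+$, and the return map to $D$ is the map $\phi$ generated by $H$, with $x$ as time.
By Proposition~\ref{prop:NM}, this flow is conjugate to the geodesic flow of some $e^{2f}g_0$, by a map fixing $N_B$ pointwise.
Hence the first return map $\phi_U$ of $\phi$ to $U$ is a leaf map, provided that almost every $\phi$-orbit visits $U$.

Fix $\eps$ so small that this applies, with room to spare, to $\phi=\tau^{\pm1}$. Then $\tau_U$ and $(\tau^{-1})_U=\tau_U^{-1}$ are leaf maps. Any $h$ as in the statement is a product of maps generated by arbitrarily small Hamiltonians with a common compact support. So it suffices to treat small $h$, and we take $\phi=\tau h$.

If $h\in\Ham(U)$, then $\phi=\tau$ outside $U$. So almost every orbit visits $U$, and $\phi_U=\tau_Uh$.

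If $h\in\Ham(W_i)$, then a $\phi$-orbit can enter $W_i$ only from $\tau^{-1}W_i\subset U'$. So an orbit avoiding $U$ is a $\tau$-orbit, and again almost every orbit visits $U$.
For $w\in W_i$, let $e(w)$ be the first of the points $\tau w,\tau^2w,\dots$ to lie in $U$. Whether or not $w\in U$, we have $\tau_U(\jmath w)=e(w)$ and $\phi_U(\jmath w)=e(hw)$. Outside $\jmath W_i$, the two return maps agree. Hence $\phi_U=\tau_U\,\jmath h\jmath^{-1}$.

In both cases, the required map is $\tau_U^{-1}\phi_U$. The same argument applies to $h^{-1}$.
\end{proof}

\subsection{Swaps}

A \emph{trapezoid} is a set $P=\{(\xi,\eta):\xi\in I,\ b(\xi)\le\eta\le a(\xi)\}$, where $I$ is a compact interval, $a,b\in C^\infty(\R)$, and $b\le a$ on $I$. The two graphs may touch on an arbitrary set. Vertical lines and intermediate graphs cut a trapezoid into finitely many trapezoids of arbitrarily small diameter.

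Let $\iota_1,\iota_2$ be symplectic embeddings of a neighbourhood of $P$ into $U$, with $\iota_1P\cap\iota_2P$ null. The associated \emph{swap} exchanges $\iota_1z$ and $\iota_2z$ for $z\in P$, and fixes all other points.

\begin{prop} \label{prop:swap}
Every swap belongs to $\Gamma$.
\end{prop}

\begin{proof}
We use two standard facts.
\begin{itemize}
\item[(T)] For an open topological disc $O$, the group $\Ham(O)$ acts transitively on $k$-tuples of symplectic embeddings of a closed disc into $O$ with disjoint images. (This follows from isotopy extension and Moser's theorem.)
\item[(C)] Suppose that bijections $k_1,k_2$ are the identity outside sets $S_1,S_2$ respectively, and that both move $S=S_1\cap S_2$ off itself. Then $k_1k_2k_1^{-1}k_2^{-1}$ acts by $z\mapsto k_1z\mapsto k_2z\mapsto z$ for $z\in S$, and fixes all other points. (This is a direct check.)
\end{itemize}
Let $W'\subset W$ be the closed discs of radii $\delta$ and $5\delta$ about $0\in\R^2$, with $\delta$ small. A \emph{copy} is a symplectic embedding $W'\to U$.
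Call $P\subset W'$ \emph{good} if, for any three copies $\iota,\iota',\iota''$ with disjoint images, $\Gamma$ contains the $3$-cycle $\iota z\mapsto\iota'z\mapsto\iota''z\mapsto\iota z$, $z\in P$. By (T), it suffices to check this for one triple.

\vspace{1ex}\noindent\emph{Step 1.}
Let $a,b:\R\to[-\delta,\delta]$ be smooth, and suppose that $P=\{b(\xi)<\eta<a(\xi)\}$ lies in $W'$. We claim that $P$ is good.

A vertical shear followed by a rigid motion gives symplectic embeddings $j_i:W\to W_i$ with $j_1^{-1}U=\{\eta>a\}$ and $j_2^{-1}U=\{\eta<b\}$.
Let $h_1,h_2\in\Ham(\Int W)$ translate $W'$ by $(0,3\delta)$ and $(0,-3\delta)$ respectively. By Lemma~\ref{lem:leaf}, $k_i=\jmath j_ih_ij_i^{-1}\jmath^{-1}\in\Gamma$.
By (T), we can conjugate $k_2$ by an element of $\Ham(U')$ so as to replace the embedding $\tau^{-1}j_2$ by $\iota=\tau^{-1}j_1$.

Now $k_1$ is the identity outside $\iota\{\eta<a\}\cup W_1$, and $k_2$ is the identity outside $\iota\{\eta>b\}\cup W_2$. These sets meet in $\iota P$, and $k_i\iota=j_ih_i$ on $P$. By (C), $\Gamma$ contains the $3$-cycle for the copies $\iota$, $j_1h_1$, $j_2h_2$. This proves the claim.

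\vspace{1ex}\noindent\emph{Step 2.}
Let $P$ and $P'$ be good, and take five copies with disjoint images. Apply (C) to the $3$-cycle of $P$ on the first three copies and the $3$-cycle of $P'$ on the last three. This shows that $P\cap P'$ is good. Rotations of good sets are also good.
A trapezoid within distance $\delta/4$ of $0$ is the intersection of a set as in Step~1 with another such set turned through a right angle. Hence it is good.

\vspace{1ex}\noindent\emph{Step 3.}
Consider a swap. Taking $\delta$ small, subdividing $P$ and translating, we may suppose that $P$ lies within $\delta/4$ of $0$ and that $\iota_1,\iota_2$ are copies. We may also suppose that there are two further copies $\iota_3,\iota_4$ whose images are disjoint from each other and from $\iota_1W'\cup\iota_2W'$.

Let $P^-$ be the part of $P$ below the graph of $\frac12(a+b)$. Cutting off the shear by $\frac12(a-b)$ gives $h\in\Ham(\Int W')$ with $hP^-=P\setminus P^-$.
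The six copies $\iota_1,\iota_2,\iota_1h,\iota_2h,\iota_3,\iota_4$ give disjoint images of $P^-$. By Step~2, $\Gamma$ contains the $3$-cycles of $P^-$ formed by $\iota_3,\iota_4$ and any one of the other four. These generate the alternating group on the six images. The swap is the even permutation $(\iota_1\ \iota_2)(\iota_1h\ \iota_2h)$.
\end{proof}

\subsection{Inserting a map into a geodesic flow}
\label{sec:insert}

Let $\Sigma_0\to S^2$ be a finite branched cover, with the pullback of the round metric. Suppose that $\sigma$ contains no branch value, and fix a lift of $\sigma$, called a \emph{slit}.
Let $g=g_k\cdots g_1\in\Gamma$, where the leaf map $g_j$ comes from the sphere $S_j=(S^2,e^{2f_j}g_0)$. We call these spheres \emph{leaves}.

Cut $S_0=\Sigma_0$ along the slit, and cut each leaf along $\sigma$. Glue the west bank of $S_j$ to the east bank of $S_{j+1}$, with indices modulo $k+1$. The resulting surface $\Sigma$ has the following properties.
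\begin{itemize}
\item There is a branched cover $\Pi:\Sigma\to S^2$, and the metric is $e^{2f}\Pi^*g_0$ with $f$ smooth and zero near the ramification points. The complex structure does not depend on the $f_j$.
\item The cut leaves form a topological disc sewn into the slit. So $\Sigma$ is homeomorphic to $\Sigma_0$, and collapsing this disc identifies their homology groups.
\item A geodesic that reaches the slit at $z\in U$ passes through $S_1,\dots,S_k$ and returns to $\Sigma_0$ at $gz$. Westward geodesics do the reverse. Almost every geodesic in the leaves belongs to one of these passages.
\end{itemize}
We say that $g$ has been \emph{inserted} at the slit. Maps can be inserted at several disjoint slits. Inserting a further map at the same slit means composing it with $g$ by lengthening the chain.

\section{Construction of the potential}
\label{sec:pot}

In this section and the next, $\nu$ is a probability measure on $\cP$. Its total mass is restored at the end of the proof.

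\subsection{The background torus}
\label{sec:torus}

We denote points of $S^2$ by nonzero vectors in $\R^3$, and take indices modulo $3$. Let $\Sigma_0$ be the double cover of $S^2$ branched over
\[
(1,1,1),\quad(1,-1,-1),\quad(-1,1,-1),\quad(-1,-1,1).
\]
It is a torus. An oriented great circle is described by its normal $\bn=(n_1,n_2,n_3)$. If it separates one branch value from the other three, then it lifts to a single null-homologous closed geodesic, which covers it twice. If it separates two from two, then it lifts to two closed geodesics with nonzero homology classes. The regions of normals corresponding to each partition are spherical polygons.

Let $\sigma_i$ be the arc joining $2e_i+e_{i+1}$ to $-2e_i+e_{i+1}$. On $\sigma_i$, coordinate $i+1$ is positive and coordinate $i+2$ vanishes. So the three arcs are disjoint and avoid the branch values. Their lifts are six slits in $\Sigma_0$.
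The great circle with normal $\bn$ crosses $\sigma_i$ in one direction, which we call positive (eastward), exactly when $\bn$ lies in
\[
U_i=\{\bn:2n_i>|n_{i+1}|\}.
\]
We identify the section $U$ at either lift of $\sigma_i$ with $U_i$. The symplectic form is then the same multiple of spherical area at all six slits, and reversal acts by $\bn\mapsto-\bn$.
The compact sets $K_i=\{\bn:n_i=\max_j|n_j|\}\subset U_i$ together form a fundamental domain for reversal.

Cyclic permutation of the coordinates lifts to an automorphism $\varrho$ of $\Sigma_0$ of order three. It fixes the point over $(1,1,1)$ and permutes the slits. Let $v_1\neq0$ be the homology class of a closed geodesic with normal $e_1$. Then $v_i=\varrho_*^{i-1}v_1$ is the class of a closed geodesic with normal~$e_i$.

\begin{lemma} \label{lem:V}
Let elements of $\Gamma$ be given at the six slits. They can be inserted so that the resulting surface is $\C/\Lambda$ with metric $-2V|dq|^2$. Here $\Lambda$ is a triangular lattice, and $V\le0$ is smooth with a finite nonempty set of zeros in $\C/\Lambda$. Moreover, $v_1,v_2,v_3\in\Lambda$ are the cube roots of unity, in an order that does not depend on the inserted maps.
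\end{lemma}

\begin{proof}
Padding with pairs $\tau_U\tau_U^{-1}$, we use the same number of leaves at each slit. Then $\varrho$ extends to a holomorphic automorphism of $\Sigma$. Uniformise $\Sigma=\C/\Lambda$ so that the fixed point is $0$ and $v_1=1$. Then $\varrho$ is multiplication by a primitive cube root of unity, namely its derivative at the fixed point, which is unaffected by grafting. This proves the statements about $\Lambda$ and the $v_i$. Finally, $\Pi$ is an elliptic function, and
\[
V=-2e^{2f}\,\frac{|\Pi'|^2}{(1+|\Pi|^2)^2}
\]
is smooth and vanishes exactly at the ramification points.
\end{proof}

By the Maupertuis principle, the flow~\eqref{eq:newton} at energy $0=\max V$ is a time change of the geodesic flow on $\Sigma$, apart from the null set of geodesics that hit a cone point. It remains to choose the inserted maps.

\subsection{The list of flights}

Choose $P_1,P_2,\ldots\in\cP$ whose empirical measures converge weakly to $\nu$. (Almost every independent sample has this property.) Number the pairs $(k,i)$, $1\le i\le k$, lexicographically by $l=1,2,\dots$, and set
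\[
r_l=e^{\sqrt k/\alpha},\qquad p_l=k^{-1}\big(e^{-\sqrt k}-e^{-\sqrt{k+1}}\big),\qquad s_l=\sum_{l'\ge l}p_{l'}\le r_l^{-\alpha}.
\]
For $0\le j\le k$, round $r_lP_i(j/k)$ to a nearest point of $\Z v_1+\Z v_2$. Since $v_1+v_2+v_3=0$, each difference $\Delta$ of consecutive points can be written as $\ell_1v_1+\ell_2v_2+\ell_3v_3$ with positive integers $\ell_1,\ell_2,\ell_3\ll1+|\Delta|$.
The corresponding \emph{round} is the path made of $\ell_1$ steps $v_1$, then $\ell_2$ steps $v_2$, then $\ell_3$ steps $v_3$.
The \emph{flight} $w_l:[0,1]\to\R^2$ is the concatenation of these $k$ rounds, each taking time $1/k$.

The uniform distance from $w_l/r_l$ to $P_i$ is at most a constant times $r_l^{-1}$ plus a constant times the modulus of continuity of $P_i$ at scale $1/k$. In particular, the paths $w_l/r_l$ are uniformly bounded.
The empirical measures of the $P_i$ are tight. So the empirical measure of the $k$ paths $w_l/r_l$ with first index $k$ converges to $\nu$ as $k\to\infty$. Also $\sum_{r_l>t}p_l\sim t^{-\alpha}$. Hence for each $\eps>0$,
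\begin{equation} \label{eq:rv}
n\sum_lp_l\,\delta_{(n^{-1/\alpha}r_l,\ w_l/r_l)}\to\alpha r^{-\alpha-1}dr\times\nu
\quad\text{weakly on $(\eps,\infty)\times C([0,1],\R^2)$.}
\end{equation}

\subsection{Storing the list}

Number the rounds of all the flights consecutively by $m=1,2,\dots$. Let $\ell_{m,1},\ell_{m,2},\ell_{m,3}$ be the step counts of round $m$. Set $d_m=p_l$, where $l$ is the flight containing round $m$. Let $u_m$ be the sum of $p_l$ over the flights whose first round is at least $m$. Define four \emph{registers}
\[
C_0=\bigcup_m\{m\}\times[0,u_m],\qquad C_i=\bigcup_m\{m\}\times[0,\ell_{m,i}d_m],\quad i=1,2,3.
\]
We regard column $m$ of $C_i$ as a tower with $\ell_{m,i}$ floors of height $d_m$. Define a partial injection $\Theta$ of the disjoint union $C=C_0\sqcup\dots\sqcup C_3$ by the following eight families of translations.
\begin{itemize}
\item In $C_0$, the interval $\{m\}\times[0,u_{m+1}]$ goes to $\{m+1\}\times[0,u_{m+1}]$.
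\item The rest of column $m$ of $C_0$ is nontrivial only if $m$ is the first round of a flight. It then has length $d_m$, and goes to the bottom floor of column $m$ of $C_1$.
\item For $i=1,2,3$, each floor of $C_i$ except the top one moves up by $d_m$.
\item For $i=1,2$, the top floor of column $m$ of $C_i$ goes to the bottom floor of column $m$ of $C_{i+1}$.
\item The top floor of column $m$ of $C_3$ goes to the bottom floor of column $m+1$ of $C_1$, unless $m$ is the last round of a flight. In that case $\Theta$ is undefined there.
\end{itemize}
The orbits of $\Theta$ are finite chains, each beginning in $\{1\}\times[0,s_1]\subset C_0$. Consider the chain beginning at a height in $(s_{l+1},s_l)$. If we record a step $v_i$ for each of its points in $C_i$, $i\ge1$, then we obtain the flight $w_l$.

Next we make this picture two-dimensional. Fix a smooth $\beta:\R\to[0,\frac14]$ that is positive exactly on $(0,1)$. Replace each point $(m,s)$ by the curve $\{(\xi,s\beta(\xi-m)):m\le\xi\le m+1\}$, and let $\Theta$ preserve $\xi-m$. Each of the eight families becomes a single map
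\begin{equation} \label{eq:move}
(\xi,\eta)\mapsto(\xi+e,\,\eta+c(\xi)),\qquad e\in\{0,1\},
\end{equation}
defined on a region $\{\xi\ge1,\ b(\xi)\le\eta\le a(\xi)\}$.

\begin{lemma} \label{lem:store}
In the symplectic coordinates $(\xi',\eta')=(-1/\xi,\ \xi^2\eta)$, the closures of the four registers and of these eight regions are trapezoids over $[-1,0]$. Each map~\eqref{eq:move} extends to a symplectic embedding of $\{\xi'<1\}$.
\end{lemma}

\begin{proof}
If round $m$ belongs to the flight $(k,i)$, then $k\gg m^{1/3}$. Moreover, $u_m$ and the heights of the three towers are $O(e^{-(1-1/\alpha)\sqrt k})$.
Since $\alpha>1$, each of $a,b,c$, and each upper boundary of a register, has the form $\sum_ma_m\beta(\xi-m)$ with $a_m$ decaying faster than every power of $m$.
Such a function, multiplied by $\xi^2$, is a smooth function of $\xi'$ that extends smoothly by zero across $\xi'=0$.
Finally, the translation $\xi\mapsto\xi+1$ becomes $(\xi',\eta')\mapsto(\xi'/(1-\xi'),\ (1-\xi')^2\eta')$.
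\end{proof}

Let $\widehat C=\{\hat z:z\in C\}$ be a second copy of the registers. Let $g_1$ exchange $z$ and $\hat z$ for all $z\in C$, and let $g_2$ exchange $\hat z$ and $\Theta z$ wherever $\Theta z$ is defined. By Lemma~\ref{lem:store}, these are products of four and eight swaps respectively. The map $g=g_2g_1$ turns each chain $z_1,\dots,z_r$ of $\Theta$ into the cycle
\begin{equation} \label{eq:cycle}
z_1\mapsto\dots\mapsto z_r\mapsto\hat z_r\mapsto\dots\mapsto\hat z_1\mapsto z_1.
\end{equation}

\subsection{Assembly}

Let $X=[0,1]^2$, with horizontal strips $X_a=[0,1]\times[\frac a4,\frac{a+1}4]$, $a=0,1,2,3$. For $\xi,u\in[0,1]$, define the baker's map $T$ of $X$ and an orientation-reversing involution $S$ of $X_2\cup X_3$ by
\[
T\big(\xi,\tfrac{a+u}4\big)=\big(\tfrac{a+\xi}4,u\big),\qquad
S\big(\xi,\tfrac{a+u}4\big)=\big(u,\tfrac{5-a+\xi}4\big).
\]
On $\cX=X\times\{\pm\}$, with normalised area $\PP$, define
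\begin{equation} \label{eq:F}
F(z,\pm)=\begin{cases}(T^{\pm1}z,\pm)&z\in X_0\cup X_1,\\ (T^{\mp1}Sz,\mp)&z\in X_2\cup X_3.\end{cases}
\end{equation}
Let
\[
A_l=\{(\xi,\eta):s_{l+1}\beta(\xi)<\eta-\tfrac14<s_l\beta(\xi)\}\subset X_1.
\]
For $z\in A_l$, set $w(z,+)=w_l$ and $w(z,-)=\check w_l$. At all other points of $\cX$, let $w$ be the zero path.

\begin{prop} \label{prop:model}
There is a potential as in Lemma~\ref{lem:V} whose flow on the whole energy surface $E=0$ is a suspension over $F:\cX\to\cX$, with the following properties.
\begin{itemize}
\item[(i)] Between consecutive visits to $\cX$, the path $q(\cdot)-q(0)$ is within bounded Fr\'echet distance of $w$.
\item[(ii)] The lattice displacement between consecutive visits is $\kappa=w(1)+\psi$, where $\psi$ is bounded and is locally constant outside finitely many compact smooth arcs.
\end{itemize}
\end{prop}

\begin{proof}
We insert finitely many swaps, as allowed by Proposition~\ref{prop:swap}.

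A \emph{piece} is a finite disjoint union of symplectic images of trapezoids. Any compact region bounded by finitely many smooth arcs meeting at nonzero angles is a piece.
A \emph{tube} is a family of closed orbits of the current flow that is disjoint from its reversal, and that is parametrised by a piece $P$ in one of the six sections, each orbit meeting $P$ once.

Suppose that we insert a swap between $P$ and a set $P'$ in the same section, where $P'$ lies outside the tube and its reversal. An orbit arriving at $P'$ then goes once around an orbit of the tube, comes back to the same point of $P'$, and continues as before. The reversed orbit does the reverse, and no other orbit changes. We call this \emph{attaching} the tube to $P'$.

Let $H\subset U_1\cap U_2\cap U_3$ be a small spherical triangle with $(1,1,1)$ in its interior. It lies in $K_1\cup K_2\cup K_3$. Each $z\in H$ is the normal of a single closed geodesic $O_z$. This geodesic is null-homologous and crosses each of the six slits once, positively.
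We use planar charts in which the symplectic form is one fixed small multiple of Euclidean area. In such a chart, $H$ contains nine disjoint squares: the unit square $X$, and squares $Q_i$, $\widehat Q_i$ containing the registers $C_i$, $\widehat C_i$, $i=0,1,2,3$, in the coordinates of Lemma~\ref{lem:store}. Fix one lift $\tilde\sigma$ of $\sigma_1$.

\vspace{1ex}\noindent\emph{Step 1: displacement.}
For $i=1,2,3$, choose a tube of closed geodesics of class $v_i$, with normals near $e_i$ and cross-section a copy of $Q_i$. Attach it to $Q_i$ at the lift of $\sigma_i$ that it crosses. The orbit through each $z\in H$ is still closed. Its class is now $v_i$ if $z\in Q_i$, $i\ge1$, and $0$ otherwise.

\vspace{1ex}\noindent\emph{Step 2: flights.}
Insert $g$ at $\tilde\sigma$. The cycles~\eqref{eq:cycle} give a tube whose cross-section is the first column of $C_0$. Attach it to $\bigcup_lA_l$, identifying the two sets by a translation in the coordinates $(\xi,\eta)$. The orbit through a point of $A_l$ now performs the steps of $w_l$ in order, together with some null-homologous loops.

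\vspace{1ex}\noindent\emph{Step 3: all other orbits.}
Reserve a tube $\cT$ of closed geodesics with normals near $(5,-4,4)\in\Int K_1$, parametrised by a symplectic embedding $j:X_2\to U_1$. These geodesics cross both lifts of $\sigma_1$ positively and both lifts of $\sigma_2$ negatively.

Up to reversal, the orbits that neither pass through $X$ nor lie in $\cT$ are of two kinds. The first kind pass through points of $H$ outside $X$ and the registers. The second kind are untouched closed geodesics with normal in some $K_i$, and these cross a lift of $\sigma_i$ positively.
Both kinds are parametrised by pieces. So they form finitely many tubes, each with a small trapezoid as cross-section and with constant homology class. Attach each of these tubes to some subset of $X$.

Now every orbit outside $\cT$ and its reversal is a closed loop $\widetilde O_z$, $z\in X$, or the reversal of such a loop. The loop $\widetilde O_z$ consists of $O_z$ together with its detours.

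\vspace{1ex}\noindent\emph{Step 4: changes of direction.}
For $z\in X_2$, swap $z$ with $jz$ at a lift of $\sigma_1$, and swap $Sz$ with $-jz$ at a lift of $\sigma_2$. The second identification is symplectic, since $S$ and the antipodal map both reverse orientation.

An orbit following $\widetilde O_z$ now enters $\cT$ at the first of these slits. It leaves $\cT$ at the second slit, along the reversal of $\widetilde O_{Sz}$. Similarly, an orbit following the reversal of $\widetilde O_{Sz}$ passes along the rest of the same orbit of $\cT$ and continues along $\widetilde O_z$. The reversed passages connect $\widetilde O_{Sz}$ with the reversal of $\widetilde O_z$. These passages exhaust $\cT$ and its reversal.

\vspace{1ex}\noindent\emph{Step 5: the baker's map.}
The affine quarter turn of a rectangle has order four and permutes its quadrants cyclically, so it is a product of three swaps. Turn each strip $X_a$ in this way, then turn $X$ in the opposite sense, and then reverse the order of the four vertical strips by two more swaps. The composition is $T$. Insert it at $\tilde\sigma$.

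Cut each loop $\widetilde O_z$ at the place where $T$ is inserted. Let $(z,+)$ be the initial vector of the cut loop, and let $(z,-)$ be the initial vector of its reversal. By Steps~3 and~4, almost every orbit on the energy surface meets these vectors, and the first return map is~\eqref{eq:F}.

Apart from the detour of Step~2, an orbit makes boundedly many passages between slits from one return to the next. Their displacement depends only on the sign and on which of finitely many trapezoids in $X$ contain $z$. Each chain of leaves is a disc in $\Sigma$, so its lift to the plane is bounded. This proves (i) and (ii).
\end{proof}

\section{The limit law}
\label{sec:limit}

\subsection{Symbolic dynamics}

Write $F^j=(z_j,\eps_j)$, and define $a_j\in\{0,1,2,3\}$ by $z_j\in X_{a_j}$. Let $\rho=r_l$ on $A_l\times\{\pm\}$, and $\rho=0$ elsewhere. Then $|w|_\infty\ll\rho$ and $|\kappa|\ll1+\rho$.

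\begin{lemma} \label{lem:symb}
(a) The variables $\omega_j=(\eps_{j+1},\,a_j\bmod2)$, $j\in\Z$, are independent and identically distributed. The variables $\omega_{j-K-1},\dots,\omega_{j+K}$ determine $\eps_j$ and the grid square of side $4^{-K}$ containing $z_j$. In particular, $F$ is Bernoulli.

(b) Uniformly in $j\ge1$ and $t,t'\ge1$,
\[
\PP(\rho>t)\ll t^{-\alpha},\qquad\PP(\rho>t,\ \rho\circ F^j>t')\ll(tt')^{-\alpha}.
\]
\end{lemma}

\begin{proof}
(a) Expand $z=(\xi,\eta)$ in base $4$ as $\eta=0.x_0x_1\ldots$ and $\xi=0.x_{-1}x_{-2}\ldots$. Code $(z,\pm)$ by the sequence $\tilde x_j=x_{\pm j}$.
By~\eqref{eq:F}, the map $F$ exchanges the symbols $2$ and $3$ in position $0$ and then shifts $\tilde x$ to the left. Hence $a_j=\tilde x_j$, apart from an exchange of $2$ and $3$ when $j<0$.

So the $a_j$ are independent, uniform, and independent of $\eps_0$. Moreover, $\eps_{j+1}=-\eps_j$ exactly when $a_j\in\{2,3\}$. It follows that the $\omega_j$ are independent and uniform, and that $(\eps_j,a_j)$ is a function of $(\omega_{j-1},\omega_j)$.

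(b) Suppose that $\rho>t$, so that $0<\eta-\frac14<\frac14t^{-\alpha}$. Then $a_0=1$, and this symbol is adjacent to a block of $[\alpha\log_4t]$ zeros. The block is on the right if $\eps_0=+$ and on the left if $\eps_0=-$. This gives the first estimate.

For the second, it suffices to show that the blocks belonging to times $0$ and $j$ are disjoint. If they overlapped, then all symbols between these times would be $0$ or $1$, so $\eps_0=\eps_j$. Both blocks would then lie on the same side, and one of them would contain the symbol $1$ belonging to the other. This is impossible.
\end{proof}

By Lemma~\ref{lem:symb}(a) and Proposition~\ref{prop:model}, the flow on $M$ is ergodic. The return time to $\cX$ has finite mean $\bar t$, because $\mu$ is finite.
By the ergodic theorem, $q(t)/t\to\int\dot q\,d\mu=0$ almost surely. Since $\kappa\in L^1$, it follows that
\begin{equation} \label{eq:mean}
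\E\kappa=0.
\end{equation}

\subsection{Convergence in discrete time}

Let $\kappa_j=\sum_{i<j}\kappa\circ F^i$. Define $Z_n\in\cC$ as follows. At time $j/n$, $0\le j<n$, the curve makes the excursion $n^{-1/\alpha}(\kappa_j+w\circ F^j)$. It then moves linearly, reaching $n^{-1/\alpha}\kappa_{j+1}$ at time $(j+1)/n$.
Let $\nu'=\bar\nu\int\beta$, and let $c_\eps$ be as in~\eqref{eq:Leps} for the measure $\nu'$.

\begin{prop} \label{prop:Z}
$Z_n\to_\PP\hL_{\nu'}$ in $\cC$.
\end{prop}

\begin{proof}
\emph{Step 1: finite range of dependence.}
Let $K=[C\log n]$. The boundaries of $A_1,\dots,A_n$ and the arcs in Proposition~\ref{prop:model}(ii) have total length $O(n)$. The remaining sets $A_l$ lie in a strip of height $s_n$.
So $(\kappa,w,\rho)$ is constant on each grid square of side $4^{-K}$, apart from squares of total area $O(n4^{-K}+s_n)$. For large $C$, this area is smaller than any prescribed power of $n^{-1}$.

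Redefine $(\kappa,w,\rho)$ to be zero on the exceptional squares. This changes $Z_n$ with probability $o(1)$, and Lemma~\ref{lem:symb}(b) still holds. Since $\kappa\in L^p$ for $1<p<\alpha$, equation~\eqref{eq:mean} becomes $\E\kappa=o(1/n)$.
By Lemma~\ref{lem:symb}(a), families of the variables $(\kappa,w,\rho)\circ F^j$ are now independent when their index sets are at distance at least $K'=2K+2$.

\vspace{1ex}\noindent\emph{Step 2: long flights.}
Fix $\eps>0$, and call $j<n$ \emph{long} if $\rho\circ F^j>\eps n^{1/\alpha}$. Consider the point process
\[
{\mathcal N}_n=\sum_{j\text{ long}}\delta_{(j/n,\ n^{-1/\alpha}\rho\circ F^j,\ (w/\rho)\circ F^j)}.
\]
The area of $A_l$ is $p_l\int\beta$. So by~\eqref{eq:rv}, the intensity of ${\mathcal N}_n$ converges weakly to $dt\times\alpha r^{-\alpha-1}dr\times\nu'$ on $\{r>\eps\}$.

Divide the indices into blocks of length $[\sqrt n]$, separated by gaps of length $K'$. By Lemma~\ref{lem:symb}(b), the expected number of long indices in gaps is $O(n^{-1/2}\log n)$, and the expected number of pairs of long indices in a common block is $O(n^{-1/2})$.
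Different blocks are independent. By the Poisson limit theorem for null arrays, ${\mathcal N}_n$ converges to the Poisson process with the limiting intensity.

Let $Z_n^\eps$ be the curve with drift $-c_\eps$ and with excursions given by ${\mathcal N}_n$. This curve depends continuously on the point configuration, provided the times are distinct. Hence $Z_n^\eps\to_\PP\hL^\eps_{\nu'}$.

\vspace{1ex}\noindent\emph{Step 3: short flights.}
Let $Y_j=(\kappa1_{\{\rho\le\eps n^{1/\alpha}\}})\circ F^j$. By~\eqref{eq:rv} and the tail bound on $\rho$, we have $n^{1-1/\alpha}\E(\kappa-Y_0)\to c_\eps$. So $n^{1-1/\alpha}\E Y_0\to-c_\eps$.
Integrating the estimates in Lemma~\ref{lem:symb}(b), and using $1<\alpha<2$, we obtain for large $n$
\[
\E|Y_0|^2\ll\eps^{2-\alpha}n^{2/\alpha-1},\qquad\E|Y_0||Y_j|\ll1\quad(j\ge1),
\]
with constants independent of $\eps$. Hence for any block $J$ of at most $K'$ consecutive indices,
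\[
\E\Big(\sum_{j\in J}|Y_j-\E Y_j|\Big)^2\ll K'\big(\eps^{2-\alpha}n^{2/\alpha-1}+K'\big).
\]
Partition the indices into consecutive blocks of length $K'$. The even blocks are independent, as are the odd blocks. Apply Doob's inequality to each family, and bound the square of an incomplete block by the sum over all blocks of the squares above. This gives
\[
\E M_n^2\ll\eps^{2-\alpha}+n^{1-2/\alpha}\log n,\qquad
M_n=n^{-1/\alpha}\max_{k\le n}\Big|\sum_{j<k}(Y_j-\E Y_j)\Big|.
\]

Now match the long excursions of $Z_n$ with those of $Z_n^\eps$. The other excursions of $Z_n$ have size $O(\eps)$, the function $\psi$ is bounded, and the number of long indices is tight. Hence
\[
d(Z_n,Z_n^\eps)\le O(\eps)+M_n+o(1)\quad\text{in probability.}
\]
Thus $\lim_{\eps\to0}\limsup_{n\to\infty}\PP(d(Z_n,Z_n^\eps)>\delta)=0$ for every $\delta>0$. Since $\hL^\eps_{\nu'}\to\hL_{\nu'}$, the result follows from~\cite[Theorem~3.2]{Bi}.
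\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}

First, start the flow on $\cX$ with distribution $\PP$. Let $t_j$ be the time of the $j$'th return. Let $n\to\infty$ through real values, and set $m=[n/\bar t\,]$.
By the ergodic theorem, $t_m/n\to1$ and $\max_{j\le m}|t_j/t_m-j/m|\to0$ almost surely. So by Proposition~\ref{prop:model}(i), the distance in $\cC$ between $Z_m$ and the function $t\mapsto m^{-1/\alpha}(q(t_mt)-q(0))$ tends to zero.

For each $\delta>0$, with probability tending to one, the part of the trajectory between times $n$ and $t_m$ lies between the returns numbered $[(1-\delta)m]$ and $[(1+\delta)m]$. By stationarity and Proposition~\ref{prop:Z}, its diameter is $O((\delta m)^{1/\alpha})$ in probability. Letting $\delta\to0$, and using $m/n\to1/\bar t$, we obtain
\[
W_n\to_\PP\hL_{c\bar\nu},\qquad c=\bar t^{-1}\textstyle\int\beta.
\]

The speed is bounded. So moving the initial condition along its orbit by time $t$ changes $W_n$ by $O(tn^{-1/\alpha})$ in the uniform norm. In particular, $d(W_n\circ F,W_n)\to0$ almost surely.
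By~\cite[Theorem~1]{Zw}, for such an asymptotically invariant sequence over an ergodic map, weak convergence under one absolutely continuous probability measure implies weak convergence under all of them.
If $\mu'$ is absolutely continuous with respect to $\mu$, then the first point at which the orbit meets $\cX$ has an absolutely continuous distribution. Hence $W_n\to_{\mu'}\hL_{c\bar\nu}$.

Finally, replacing $V$ by $a^2V$ replaces $q(t)$ by $q(at)$, and so replaces $c$ by $ac$. Thus every positive multiple of $\bar\nu$ occurs. By~\eqref{eq:sym}, this proves that (a) implies (c). \qed

\section{Examples revisited}
\label{sec:ex}

Evaluation at a fixed time $t$ is continuous at curves with no excursion at $t$. So convergence to $\hL_\nu$ in $\cC$ implies convergence of the finite-dimensional distributions to those of $L$.

\begin{example}[Details for Example~\ref{ex:1}]
Take straight profiles $P(s)=s\omega$, where $\omega$ is distributed according to a finite symmetric measure on the unit circle. Then $\check P=-P$, so $\hL_\nu$ is reversible, and $L$ is an arbitrary symmetric $\alpha$-stable L\'evy process. The curve $\hL_\nu$ is the completed graph of $L$, and on completed graphs $d$ is the strong $\cM_1$ metric. A suitable multiple of the uniform measure gives the generator $-(-\Delta)^{\alpha/2}$.
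\end{example}

\begin{example}[Details for Example~\ref{ex:2}]
Let $P$ be a semicircle from $0$ to a uniformly distributed unit vector, turning left or right with equal probability. Then $\hL_\nu$ is reversible and $L$ is isotropic.
The supremum of the first coordinate is a continuous functional on $\cC$, and is also continuous in each Skorohod topology. Its value on $\hL_\nu$ is at least its value on~$L$. The inequality is strict with positive probability, for instance when one very large semicircle bulges to the right of both its endpoints. So the two values have different laws, and $W_n$ does not converge in any Skorohod topology.
\end{example}

\begin{example}[Details for Example~\ref{ex:3}]
Let $\nu=\check\nu$ be carried by profiles with $P(1)=0$. Then $L=0$, while $\max_t|W_n(t)|$ converges in distribution to $\max_ir_i|P_i|_\infty$. This has distribution function $\exp\big(-x^{-\alpha}\int|P|_\infty^\alpha\,d\nu\big)$.
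\end{example}

\end{document}
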